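# The exponential growth conjecture for the Novikov complex: counterexamples, dimension three, and smooth density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Novikov conjectured that the incidence coefficients of his complex generically grow at most exponentially. Arnold stated the same for the total number of trajectories. Pajitnov proved the first statement for a $C^0$-generic gradient and the second for a $C^0$-dense set of gradients. We determine what happens in the finer topologies.

Novikov's statement is false for $C^r$-generic gradients, $1\le r\le\infty$: counterexamples with arbitrarily fast growth exist in every nonzero cohomology class of every closed manifold of dimension at least 4. There is also a real analytic counterexample. In dimension 3 Novikov's statement holds for every transverse gradient, while Arnold's fails generically in an open set. In all dimensions, and for every Morse form, both estimates hold on a $C^\infty$-dense set of transverse gradients.

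## Introduction

### A. The exponential growth conjecture

The boundary operator in the Novikov complex of a Morse map $f:M\to S^1$ has matrix entries $\sum n_kt^k\in\mathbf Z((t))$. The integer $n_k$ is the signed number of gradient trajectories which join two given critical points and wind $k$ times around the circle. Novikov's conjecture says that generically $|n_k|$ is bounded by an exponential in $k$. Arnold's version asks for the same bound without signs. See [20, p. 229], [1, p. 83] and the discussion in [23].

The main positive results are due to Pajitnov. For a $C^0$-open and dense set of transverse gradients he proved that these series are rational [21], [23]. In [22, Theorems A–C] he obtained rationality and exponential estimates for larger coverings and for Morse forms. In [22, Theorems D, E] he proved Arnold's estimate on a $C^0$-dense set. The radius of convergence can be arbitrarily small [25]. Burghelea and Haller [8] deduced Novikov's estimate from exponential volume growth of the descending discs, and conjectured that this growth property always holds.

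To our knowledge, no example of superexponential growth was known, and no density result in a topology finer than $C^0$.

### B. Terminology

Throughout, $M$ is a closed connected $n$-manifold and $\omega$ is a Morse form with $[\omega]\ne0$. Its set of zeros is $S(\omega)$, and its period homomorphism is $\{\omega\}:\pi_1M\to\mathbf R$.

As in [21], an *$\omega$-gradient* is a $C^\infty$ vector field $v$ with the following two properties. First, $\omega(v)>0$ off $S(\omega)$. Second, each zero has a chart $(x_-,x_+)\in\mathbf R^i\times\mathbf R^{n-i}$ in which $v=(-x_-,x_+)$ and $\omega$ is the differential of a diagonal quadratic form. We call $v$ *transverse* if all descending discs are transverse to all ascending discs. The sets of all gradients and of transverse gradients are denoted by $\mathcal G(\omega)$ and $\mathcal Gt(\omega)$.

A *trajectory* means a trajectory $\gamma$ of $-v$, and its *energy* is $-\int_\gamma\omega$. For $v\in\mathcal Gt(\omega)$, let $N(L;v)$ be the number of trajectories of energy at most $L$ which join zeros of adjacent indices.

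Choose liftings of the zeros to the universal covering $\widetilde M$ and orient the descending discs. For $\operatorname{ind}x=\operatorname{ind}y+1$ the incidence coefficient is $\tilde n(\tilde x,\tilde y;v)=\sum n_gg$, where $n_g$ is the signed number of trajectories from $\tilde x$ to $\tilde yg$. It is *of exponential growth* if, for some $C$,
$$\sum_{\{\omega\}(g)\ge -L}|n_g|\le Ce^{CL}\qquad(L\ge0).$$

A property is *generic* in $\mathcal U\subset\mathcal G(\omega)$ if it holds on a $C^\infty$-dense subset which is a countable intersection of $C^1$-open subsets of $\mathcal U$. Such a subset is residual in every $C^r$ topology, $1\le r\le\infty$.

### C. Statement of the results

*1. Generic counterexamples*

**Theorem A.** *Let $n\ge4$ and $0\ne\xi\in H^1(M,\mathbf R)$. There exist a Morse form $\omega$ of class $\xi$, zeros $x,y$ of indices $2,1$, an element $t\in\pi_1M$ with $\xi(t)<0$, and a nonempty $C^1$-open set $\mathcal U\subset\mathcal G(\omega)$ such that:*

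1. *for transverse $v\in\mathcal U$ and suitable liftings, $\tilde n(\tilde x,\tilde y;v)=\sum_{k\ge0}n_k(v)t^k$;*
2. *given any sequence $(a_k)$, a generic $v\in\mathcal U$ is transverse and satisfies $|n_k(v)|>a_k$ for infinitely many $k$.*

For $a_k=k!$ the series has zero radius of convergence. So the $C^0$ topology in [22, Theorems A–C] cannot be replaced by the $C^1$ topology. By [8, Theorem 3], the conjecture of Burghelea and Haller is false too.

*2. An analytic counterexample*

**Theorem B.** *For every sequence $(a_k)$ there exist a real analytic Morse map $S^2\times T^4\to S^1$ and a real analytic Riemannian metric with the following properties. The Riemannian gradient is transverse, and one of its incidence coefficients $\sum n_kt^k\in\mathbf Z((t))$ satisfies $|n_k|>a_k$ for infinitely many $k$.*

*3. Three-manifolds*

The bound $n\ge4$ in Theorem A is sharp.

**Theorem C.** *If $n\le3$, then for every Morse form $\omega$ and every $v\in\mathcal Gt(\omega)$ all the coefficients $\tilde n(\tilde x,\tilde y;v)$ are of exponential growth.*

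This depends on cancellation of signs.

**Theorem D.** *Let $n=3$ and $0\ne\xi\in H^1(M,\mathbf R)$. There exist a Morse form $\omega$ of class $\xi$, zeros $x,y$ of indices $2,1$, an element $t\in\pi_1M$, and a nonempty $C^2$-open set $\mathcal U\subset\mathcal G(\omega)$ with the following property. Given any sequence $(a_k)$, a generic $v\in\mathcal U$ is transverse and, for infinitely many $k$, has more than $a_k$ trajectories from $\tilde x$ to $\tilde yt^k$.*

For $n\le2$ the function $N(L;v)$ is bounded, because one of the two discs involved is one-dimensional.

*4. Smooth density of the exponential estimate*

**Theorem E.** *For every $n$ and every Morse form $\omega$, the set of $v\in\mathcal Gt(\omega)$ such that $N(L;v)\le Ce^{CL}$ for some $C$ and all $L\ge0$ is $C^\infty$-dense in $\mathcal G(\omega)$.*

For these gradients all the coefficients $\tilde n(\tilde x,\tilde y;v)$ are of exponential growth.

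We do not decide the conjecture when genericity is understood in the sense of measure (for periodic points, see [4]). We also leave open the analytic case in dimensions 4 and 5.

### D. Sources of the methods

Section 2 uses a blender of Bonatti and Díaz [6]. Raising the order of a contact by merging two contacts is an idea of Gonchenko, Turaev and Shilnikov [10], [11]; see [18] for higher dimensions. Kaloshin [14] used degeneracies of high order to obtain fast growth of periodic orbits. To prevent cancellation of signs, we work in codimension two and change a linking number.

Section 3 adapts Kozlovski's example in the dynamics of intersections [16].

Section 5 follows the Nash approximation method of Artin and Mazur [2]; see also [13], [3], [29]. It needs two further steps: a Nash model for the passage through a critical level, and transversality within one finite-dimensional family. For the second we use the degeneration of the diagonal of a flag variety (see [7]). It plays the role of the quick flows of [21].

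## §1. Preliminaries

The first lemma is a form of the rational approximation in [22, §2B].

**Lemma 1.1.** *Let $v\in\mathcal G(\omega)$. There exist a Morse map $f:M\to\mathbf R/\mathbf Z$, with indivisible class and distinct critical values, and a constant $C$ with the following property. Every $\omega$-gradient $w$ which is $C^0$-close to $v$ is an $f$-gradient and satisfies $df(w)\le C\omega(w)$.*

*Proof.* Fix small balls around the zeros. Every class in $H^1(M,\mathbf R)$ has a representative vanishing on them, and $\omega(v)$ has a positive lower bound outside them. So we can make the class rational by adding a small closed form which vanishes on the balls. Rescale and integrate. Then separate the critical values by adding a small function which is constant on each ball. $\square$

**Lemma 1.2.** *Let $\Sigma$ be a compact hypersurface transverse to $v$, and fix a thin flow box over it. Let $\psi$ be a diffeomorphism of $\Sigma$ close to the identity and supported in the interior. There is an $\omega$-gradient, equal to $v$ outside the box, whose passage map through the box is $\psi$. It tends to $v$ in $C^r$ as $\psi\to\mathrm{id}$ in $C^{r+1}$.*

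*Proof.* Join the identity to $\psi$ by an isotopy along short geodesics, stationary near its ends. Add its velocity field to $-v$. $\square$

We use the following standard consequences of the Kupka–Smale theorem and of compactness of broken trajectories (see [24]).

- Transversality along all connecting trajectories of energy at most $L$ is a $C^1$-open condition.
- Where it holds, the signed and unsigned numbers of trajectories between zeros of adjacent indices, in a homotopy class of energy at most $L$, are locally constant.
- It can be achieved by a $C^\infty$-small perturbation vanishing on a fixed union $K$ of small closed balls around the zeros.

The first two statements also hold for Riemannian gradients.

The $\omega$-gradients with a given restriction to $K$ form a Baire space in the $C^\infty$ topology, and all perturbations in §2 vanish on $K$. So countably many $C^1$-open sets, each shown to be dense by such perturbations, have a $C^\infty$-dense intersection.

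## §2. Generic superexponential growth

Put $d=n-1$.

### A. Reduction to a return map

Let $\mathbf D,H_+,H_-,Z$ be closed balls in $\mathbf R^d$. Assume that $H_+\cap\mathbf D=\emptyset$, and that $H_-,Z$ are disjoint and lie in $\operatorname{Int}\mathbf D$. Let $\varphi_0$ be the end of a compactly supported isotopy of $\mathbf R^d$ with
$$\varphi_0(\mathbf D\cup H_+)\subset\operatorname{Int}\mathbf D,\qquad \varphi_0(H_-\cup Z)\subset\operatorname{Int}Z.\tag{2.1}$$
We specify $\varphi_0$ later.

Choose an embedded orientation-preserving loop in $M$ on which $\xi$ takes a value $c>0$. Represent $\xi$ by a Morse form equal to $c\,d\theta$ on a tubular neighbourhood $\mathbf R^d\times\mathbf R/\mathbf Z$ of the loop. Take a gradient which is vertical there for $-\frac12\le\theta\le0$, and whose trajectories have return map $\varphi_0$ on $\{\theta=0\}$.

Now create two standard cancelling pairs of zeros.

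- In $H_+\times\,]-\frac12,0[$ create a pair of indices $3,2$. Call the zero of index 2 $x$.
- In $H_-\times\,]-\frac12,0[$ create a pair $q,y$ of indices $2,1$, joined by one transverse trajectory.

Denote the resulting form by $\omega$ and its gradient by $v_0$.

Let $v$ be $C^1$-close to $v_0$. The descending disc of $x$ first meets $\{\theta=0\}$ in a circle $A\subset\mathbf D$. The ascending disc of $q$ first meets it in a sphere $B\subset\operatorname{Int}H_-$ of codimension 2. The ascending disc of $y$ first meets it in a cooriented hypersurface $\Delta$, and $\Delta\cup B$ is a compact subset of $\operatorname{Int}H_-$. A small meridian of $B$ descends to a circle parallel to the descending circle of $q$. Hence it has intersection number $\pm1$ with $\Delta$.

The return map $\varphi$ of $v$ is an embedding of $\mathbf D\setminus(\Delta\cup B)$ into $\mathbf D$. It is $C^1$-close to $\varphi_0$ off $\operatorname{Int}H_-$, and it sends the points of $H_-\cup Z$ where it is defined into $Z$. Thus all trajectories issuing from $x$ stay in the solid torus, and each orbit of $\varphi$ visits $H_-$ at most once.

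The set $A_k=\varphi^k(A)\cap\operatorname{Int}H_-$ is a one-dimensional submanifold, closed in $\operatorname{Int}H_-$. For transverse $v$ and suitable liftings we obtain
$$\tilde n(\tilde x,\tilde y;v)=\sum_{k\ge0}(A_k\cdot\Delta)\,t^k,\tag{2.2}$$
where $t$ is the class of the core traversed downwards.

By Lemma 1.2 we may replace $(\varphi,A)$ by $(\psi\varphi,\psi A)$, keeping $B$ and $\Delta$, for any $\psi$ close to the identity and supported in $\operatorname{Int}\mathbf D$. If $\psi$ is supported in $H_-$, this replaces $A_k$ by $\psi(A_k)$.

A regular curve $\gamma$ has *contact of order $\ge m$* with a submanifold $Y$ at $\gamma(0)$ if $\operatorname{dist}(\gamma(s),Y)=O(|s|^{m+1})$. For an immersed $Y$ we refer to one local branch.

**Lemma 2.1.** *Let $d\ge3$, and suppose that $A_k$ has contact of order $\ge m\ge1$ with $B$. For every $a>0$ there are diffeomorphisms $\psi$ supported in $H_-$, arbitrarily $C^m$-close to the identity, such that $\psi(A_k)\cap B=\emptyset$ and $|\psi(A_k)\cdot\Delta|>a$.*

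*Proof.* Take local coordinates $(s,w,z)\in\mathbf R\times\mathbf R^{d-3}\times\mathbf C$ in which $B=\{z=0\}$ and $A_k=\{(s,0,z(s))\}$, with $z(s)=O(s^{m+1})$. Let $\chi,\beta$ be cut-off functions equal to 1 near the origin. Subtract $\chi(s/\delta)\beta(w,z)z(s)$ from the last coordinate. This perturbation has $C^m$-norm $O(\delta)$, and it puts a segment of the curve inside $B$. Fix $\delta$ and an integer $N>2a$.

By general position, an arbitrarily $C^\infty$-small perturbation makes the whole curve disjoint from $B$. The segment becomes $(s,w_1(s),z_1(s))$, where $z_1$ has no zeros and is as $C^\infty$-small as we wish.

Form a second curve by replacing $z_1(s)$ with $e^{iN\vartheta(s)}z_1(s)$, where $\vartheta$ increases from $0$ to $2\pi$ inside the segment. Since $N$ was fixed before $z_1$, this change is also realized by an arbitrarily small diffeomorphism.

In the complement of $B$, the difference of the two curves is homologous to $N$ meridians. Their intersection numbers with $\Delta$ therefore differ by $\pm N$. One of the two exceeds $a$ in absolute value. $\square$

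### B. The choice of $\varphi_0$ for $d\ge3$

We prescribe $\varphi_0$ on finitely many disjoint convex bodies, by orientation-preserving affine maps with disjoint images.

*Two saddles.* On balls $N_P,N_Q$ centred at fixed points $P,Q$, the map is linear and contracts the stable subspaces.

- At $P$ there are two nonreal eigenvalues $\lambda,\bar\lambda$ with $|\lambda|>1$. The others have modulus less than 1.
- At $Q$ there are an eigenvalue $\mu>1$ and two nonreal eigenvalues $\nu,\bar\nu$ with $|\nu|<1$. The others have modulus less than $|\nu|$.

Thus $W^u(Q)$ is a curve and $W^s(P)$ has codimension 2.

*A blender.* Far from these balls take the cube $[-1,1]^d$, with coordinates $(\rho,\eta,\zeta)\in\mathbf R\times\mathbf R\times\mathbf R^{d-2}$. On its slabs $K_\pm=\{|\rho\mp\frac12|\le\frac15\}$ put
$$\varphi_0(\rho,\eta,\zeta)=\left(10\rho\mp5,\ \tfrac34\eta\pm\tfrac18,\ \tfrac1{10}\zeta\pm(\tfrac12,0,\dots,0)\right).$$

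*Transitions.*

- The box $K_0=[-\frac1{10},\frac1{10}]^2\times[-2,2]^{d-2}$ goes into $N_P\setminus\varphi_0(N_P)$, with $\{\rho=\eta=0\}$ going into the stable subspace.
- A small box $K_Q\subset\varphi_0(N_Q)\setminus N_Q$ goes onto $[-2,2]\times[-\frac1{10},\frac1{10}]^{d-1}$, with the unstable axis of $Q$ going to the $\rho$-axis.
- Take two small boxes in $\varphi_0(N_P)\setminus N_P$ centred on the unstable plane. The first goes into $N_Q\setminus\varphi_0(N_Q)$, so that this plane crosses the stable hyperplane of $Q$ transversally. The second goes into $H_-$, so that the plane crosses $B$ transversally at some point.
- The ball $H_+$ goes into $N_Q\setminus\varphi_0(N_Q)$, so that $A$ crosses the stable hyperplane transversally at some point.
- The balls $H_-$ and $Z$, placed away from the other bodies, go into $\operatorname{Int}Z$.

Let $\mathbf D$ contain all these bodies except $H_+$, and all the images. To obtain $\varphi_0$, first compress $\mathbf D\cup H_+$ into $\operatorname{Int}\mathbf D$ by an isotopy. Then apply the disc theorem [26] in $\operatorname{Int}\mathbf D$: any two orientation-preserving embeddings of a finite disjoint union of balls differ by a compactly supported isotopy. The resulting map satisfies (2.1).

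Let $\mathcal U$ be a small $C^1$-neighbourhood of $v_0$. The saddles, the inequalities on their eigenvalues and the three transverse intersections persist in $\mathcal U$.

An *$m$-connection* is an orbit along which $W^u(Q)$ has contact of order $\ge m$ with $W^s(P)$. So a $0$-connection is just an orbit going from $Q$ to $P$.

**Lemma 2.2.** *Let $v\in\mathcal U$ and fix finitely many of its connections. An arbitrarily $C^\infty$-small perturbation, supported away from their closures and from $P,Q$, creates another $0$-connection.*

*Proof.* We use maximum norms. A *vertical disc* is the graph of a $\frac1{100}$-Lipschitz map
$$[-1,1]^{d-2}\ni\zeta\mapsto(\rho,\eta)\in[-1,1]\times[-\tfrac13,\tfrac13].$$
A *horizontal curve* is a $\frac1{100}$-Lipschitz graph over $\rho\in[-1,1]$ contained in the cube. The following two properties hold.

(a) The preimage of a vertical disc contains a vertical disc lying in $K_+$ or in $K_-$.

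(b) The image of the part of a horizontal curve in $K_\pm$ contains a horizontal curve. If a point of $K_\pm$ is mapped into the cube, its distance from the curve, measured at constant $\rho$, is multiplied by at most $\frac45$.

To check (a) for $\varphi_0$, suppose that $\eta\ge0$ at $\zeta=0$. The preimage in $K_+$ then has $|\rho-\frac12|\le\frac1{10}$ and $\eta\in[-0.18,0.28]$, and its Lipschitz constant is at most $\frac2{1500}$. The other case is symmetric. Property (b) holds for $\varphi_0$ with factor $\frac34$. All the required inequalities are strict, so (a) and (b) hold throughout a sufficiently small $\mathcal U$.

There is a vertical disc $\Sigma_0\subset W^s(P)\cap\operatorname{Int}K_0$. By (a) there are vertical discs $\Sigma_j\subset K_{\epsilon_j}$ with $\varphi(\Sigma_j)\subset\Sigma_{j-1}$. Take $z\in\bigcap_j\varphi^j(\Sigma_j)$.

The set $\varphi(K_Q)$ contains a horizontal curve in $W^u(Q)$. Push this curve through $K_{\epsilon_j},\dots,K_{\epsilon_1}$. By (b) we obtain points $z_j\in W^u(Q)$ converging to $z$, whose backward orbits lie in $K_\pm\cup K_Q\cup N_Q$. The forward orbit of $z$ lies in $N_P$. So a diffeomorphism $\psi$ supported in a ball around $z$ in $K_0$, with $\psi(z_j)=z$, creates a connection.

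The backward orbit of $z$ stays in $K_\pm$, so $z$ is not in the closure of the given connections. Fix the ball so that it misses them, and let $j\to\infty$. $\square$

### C. Contacts of high order

Call $\varphi$ *prepared* if it is $C^\infty$-linearizable near $P$ and $Q$, and the arguments of $\lambda$ and $\nu$ are irrational multiples of $\pi$. By Sternberg's theorem [28], a hyperbolic germ is $C^\infty$-linearizable if no eigenvalue is a product of two or more eigenvalues, repetitions allowed. Hence prepared maps are $C^\infty$-dense.

We use the following elementary fact.

**(J)** Suppose that the $r$-jets of two sequences of parametrized curves converge to the same jet at a point $z$, with nonzero velocity. Then the first jets are carried to the second by diffeomorphisms supported in any prescribed ball around $z$ and converging to the identity in $C^\infty$.

**Lemma 2.3.** *If a prepared map has two distinct $m$-connections, an arbitrarily $C^\infty$-small perturbation produces an $(m+1)$-connection. The perturbation can be supported away from $P,Q$ and from any finite set of other connections.*

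*Proof.* Put $r=m+1$. Let $O_1,O_2$ be the two connections, and let $O_0$ be an orbit of transverse intersection of $W^u(P)$ and $W^s(Q)$. In linearizing charts at $P$ and $Q$ respectively, write
$$\varphi(u,w)=(\lambda u,Lw),\quad u\in\mathbf C;\qquad \varphi(\rho,\zeta)=(\mu\rho,\Lambda\zeta),\quad\zeta\in\mathbf R^{d-1}.$$
Let $E$ be the invariant plane of $\Lambda$ belonging to $\nu,\bar\nu$. Components in $E$ are taken with respect to the invariant splitting. We introduce three pieces of data.

- Near a point $z_1\in O_1$ close to $P$, parametrize $W^u(Q)$ as $(u(\sigma),w(\sigma))$. Then $u(\sigma)=a\sigma^r+O(\sigma^{r+1})$.
- Near a point $z_2=(\rho_2,0)\in O_2$ close to $Q$, write $W^s(P)=\{b=0\}$, where $b$ is a submersion to $\mathbf R^2$. Then $b(\rho_2+\sigma,0)=\beta\sigma^r+O(\sigma^{r+1})$.
- Near a point $z_0\in O_0$ close to $P$, parametrize the curve $W^u(P)\cap W^s(Q)$ as $\Gamma(s)$. Choose $l$ so that $\varphi^lz_0$ is close to $Q$. Write the $r$-jets of $\Gamma$ and $\varphi^l\Gamma$ as $(\sum c_js^j,0)$ and $(0,\sum e_js^j)$.

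We may assume that $a\ne0$, that $\beta\ne0$, that $db(z_2)$ is injective on $E$, and that $e_1$ has a nonzero $E$-component. Indeed, these conditions are achieved by small perturbations near one point of each orbit which fix that point and keep the contacts of order $\ge m$. They are unchanged when the chosen points are moved along their orbits towards the saddles. So we may then shrink the charts and assume again that $\varphi$ is linear in them.

We may also assume that $c_r\ne0$ and that $e_r$ has a nonzero $E$-component. For $r=1$ this already holds. For $r\ge2$, substitute $s+\kappa s^r$ for $s$, with generic $\kappa$.

*Passage near $P$.* The argument of $\lambda$ is an irrational multiple of $\pi$, so there are sequences $k\to\infty$ and $\delta\to0^+$ with $\lambda^ka\delta^r\to c_r$. Put
$$\gamma(\sigma)=\Big(u(\sigma)+\lambda^{-k}\sum_{j<r}c_j(\sigma/\delta)^j,\ w(\sigma)\Big).$$
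Since $\lambda^{-k}\delta^{-j}=O(\delta^{r-j})$, the $r$-jet of $\gamma$ tends to that of $(u,w)$. The $r$-jet of $s\mapsto\varphi^k\gamma(\delta s)$ tends to that of $\Gamma$.

*Passage near $Q$.* Choose $e\in E\setminus0$ with $db(e)=-\beta$. The curve $(\rho_2+\sigma,e\sigma^r)$ has contact of order $\ge r$ with $W^s(P)$.

The pair $\nu,\bar\nu$ dominates the other eigenvalues of $\Lambda$ and rotates $E$ by an irrational angle. Hence there are sequences $k'\to\infty$ and $\varepsilon\to0^+$ with $\varepsilon^{-r}\Lambda^{k'}e_r\to e$, and then $\|\Lambda^{k'}\|=O(\varepsilon^r)$. Put
$$\gamma'(s)=\Big(\mu^{-k'}(\rho_2+\varepsilon s),\ \sum_{j\le r}e_js^j\Big).$$
The $r$-jet of $\varphi^{-l}\gamma'$ tends to that of $\Gamma$, and
$$\varphi^{k'}\gamma'(\sigma/\varepsilon)=\Big(\rho_2+\sigma,\ \sum_{j\le r}\varepsilon^{-j}\Lambda^{k'}e_j\sigma^j\Big)\longrightarrow(\rho_2+\sigma,e\sigma^r).$$

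*Joining the pieces.* Apply (J) in small balls around $z_1,z_0,z_2$ to close the three gaps between these jets. The intermediate points of the orbit are uniformly close to the closed set
$$(O_0\cup O_1\cup O_2\cup\{P,Q\})\setminus\{z_0,z_1,z_2\},$$
so they avoid the balls. The perturbed map therefore carries the $r$-jet of $W^u(Q)$ at $z_1$ to the jet $(\rho_2+\sigma,e\sigma^r)$, up to rescaling of the parameter. This is an $r$-connection. The balls can be chosen to miss the other connections. $\square$

**Proposition 2.4.** *Let $m,l\ge1$. The gradients for which some $A_k$ with $k\ge l$ has contact of order $\ge m$ with $B$ are $C^\infty$-dense in $\mathcal U$.*

*Proof.* Make $\varphi$ prepared and create $2^m$ connections by Lemma 2.2. Merge them in pairs repeatedly by Lemma 2.3. We obtain an $m$-connection. Let $z$ be one of its points.

The curve $A$ crosses $W^s(Q)$ transversally, so pieces of $\varphi^i(A)$ converge in $C^\infty$ to the germ of $W^u(Q)$ at $z$. This is the inclination lemma, which is immediate in the linear chart. In the same way, pieces of $\varphi^{-i}(B)$ converge to the germ of $W^s(P)$ at $z$.

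Hence there are curves in $\varphi^i(A)$ and in $\varphi^{-i}(B)$ whose $m$-jets have a common limit at $z$. The orbit segments joining them to $A$ and to $B$ do not otherwise visit a fixed small ball around $z$. Apply (J) in that ball. Then $A_{2i}$ has the required contact with $B$. $\square$

### D. Proofs of Theorems A and D

*Proof of Theorem A.* Assertion 1 is (2.2).

Let $\mathcal O_l$ consist of those $v\in\mathcal U$ for which there is $k\ge l$ such that $v$ is transverse up to the energy of the trajectories from $\tilde x$ to $\tilde yt^k$, and $|A_k\cdot\Delta|>a_k$. This set is $C^1$-open.

To approximate a given gradient in $C^r$, apply Proposition 2.4 with $m=r+1$, and then Lemma 2.1. Since now $A_k\cap B=\emptyset$, a further small perturbation achieves transversality without changing $A_k\cdot\Delta$. As $r$ is arbitrary, $\mathcal O_l$ is $C^\infty$-dense. The intersection $\bigcap_l\mathcal O_l$ is the required generic set. $\square$

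*Proof of Theorem D.* Here $d=2$ and $\Delta$ is a curve. Using the disc theorem as before, choose $\varphi_0$ satisfying (2.1) with a dissipative saddle $O\notin Z$. We require that $O$ have a quadratic homoclinic tangency, that $A$ cross $W^s(O)$ transversally, and that $W^u(O)$ cross $\Delta$ transversally.

We use two theorems on surface diffeomorphisms.

- Arbitrarily near such a map there is a $C^2$-open set in which maps with a homoclinic tangency of the continuation of $O$ are $C^\infty$-dense (Newhouse [19]; see [27, Ch. 6]).
- For any $r$ and $m$, a map with a homoclinic tangency of $O$ can be $C^r$-approximated by one with a tangency of order $\ge m$ between invariant manifolds of saddles homoclinically related to $O$ ([10], [11]).

The orbits concerned stay in $\mathbf D\setminus H_-$. The return map on this set extends, by a cut-off, to a diffeomorphism depending continuously on $v$. By Lemma 1.2 both theorems therefore apply to our return maps. Let $\mathcal U$ be the $C^2$-open set of gradients given by the first.

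The second theorem, the $C^m$ inclination lemma and (J) show, as in Proposition 2.4, that contacts of order $\ge m$ between $\Delta$ and some $A_k$ with $k\ge l$ occur densely in $\mathcal U$. The cut-off in Lemma 2.1 then puts a segment of $A_k$ inside $\Delta$. A rapid oscillation of sufficiently small amplitude turns this segment into more than $a_k$ transverse intersections. The proof ends as for Theorem A. $\square$

## §3. An analytic example

In this section the vector fields are not required to have the standard form near their zeros.

### A. A family of vector fields

On the unit sphere $S^2$ put $h=X_1^2+2X_2^2+3X_3^2+X_2/10$. This function has two maxima $m_\pm$, two minima $n_\pm$, and two saddles $s_\pm$ with values $2\pm\frac1{10}$. The circles $X_1=0$ and $X_3=0$ contain all the separatrices of $-\nabla h$. The trajectories from $m_+$ to $n_+$ fill the region $X_1>0,\ X_3>0$. They form an open interval $I$, whose two ends break at $s_+$ and $s_-$ respectively.

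Choose smooth functions $b_+,b_0,b_-\ge0$ with disjoint supports. Outside thin flow collars of the curves $h=\frac52$ and $h=2$, they are the characteristic functions of $\{h>\frac52\}$, $\{2<h<\frac52\}$ and $\{h<2\}$. In the collars they are monotone functions of the flow time.

Write a point of $T^4$ as $(t,w)$, where $w=(\theta,z)$ and $z=z_1+iz_2$. Choose analytic Morse maps $\rho_\pm:S^1\to S^1$ of degree one, each with two critical points, such that $0$ is a local minimum of $\rho_+$ and a local maximum of $\rho_-$. Put
$$c(w)=\cos2\pi\theta+\cos2\pi z_1+\cos4\pi z_2,$$
$$g_+=\rho_+(t)+c(w),\qquad g_-=\rho_-(t)+c(w-\tau).$$
Let $Y$ be the vector field $\dot t=-1,\ \dot\theta=\alpha,\ \dot z=G(t,\theta)$. On $S^2\times T^4$ define
$$-v=-\nabla h-b_+\nabla g_++b_0Y-b_-\nabla g_-.$$
The parameters are $\alpha\in\mathbf R$, $\tau\in\mathbf R^3$, and a function $G:T^2\to\mathbf C$ whose Fourier coefficients satisfy $\sum|G_{jl}|e^{|j|+|l|}<\infty$. They form a Banach space $\mathcal P$.

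Choose functions $\chi_\pm$, locally constant outside the collars, equal to 1 on $\operatorname{supp}b_\pm$ and to 0 on the other two supports. Regard $g_\pm-t$ as real functions, and put
$$f=Kh+t+\chi_+(g_+-t)+\chi_-(g_--t)\pmod 1.$$
The terms of $df(v)$ containing $d\chi_\pm$ are bounded and supported in the collars. The remaining terms are
$$K|\nabla h|^2+b_+|\nabla g_+|^2+b_0+b_-|\nabla g_-|^2.$$
So for large $K$ we have $df(v)>0$ off the zeros of $v$. The zeros lie over $m_\pm$ (*upper* zeros) and over $s_-,n_\pm$ (*lower* zeros). Near them $f$ is a Morse function and $v$ is its gradient for a product metric.

For a trajectory $s$ on $S^2$ which starts at a maximum and does not end at $s_+$, let $T(s)$ be the time integral of $b_0$ along it. Multiply $b_0$ by a generic positive constant. By Sard's theorem we may then assume that every integer is a regular value of $T$, and that $T$ is not an integer on the separatrices entering $s_-$. This means that the quotient flow on $S^2\times S^1_t$ is transverse. That flow does not depend on the parameters.

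**Lemma 3.1.** *The field $v$ is transverse for a residual set of parameters.*

*Proof.* For two upper zeros, or two lower zeros, transversality follows from the product structure. For an upper and a lower zero, compare their discs on a cross-section between $\operatorname{supp}b_0$ and $\operatorname{supp}b_-$. They fibre over transverse discs of the quotient flow. Changing $\tau$ fixes the descending disc and translates the ascending disc along the fibre $T^3$. Sard's theorem therefore gives transversality for almost every $\tau$. Transversality up to a given energy is an open condition, and the lemma follows. $\square$

### B. The incidence coefficient

Put $z^0=\frac12+\frac i4$. Let $p$ be the critical point of $g_+$ of index 1 whose descending disc is the circle $\{t=0,\ z=z^0\}$ minus a point. Let $q$ be the critical point of $g_-$ of index 2 whose ascending disc is $\{t=0\}\times(S^1\setminus\text{point})\times J$. Here $J\subset T^2$ is the translate by $\tau$ of the segment $\{z_1=0,\ 0<z_2<\frac12\}$.

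The zeros $x=(m_+,p)$ and $y=(n_+,q)$ have indices 3 and 2. A trajectory joining them lies over some $s\in I$ with $T(s)=k\in\mathbf Z$, and it contributes to the coefficient $n_k$. The trajectories over such an $s$ correspond to the intersections of $J$ with the closed curve
$$c_k(\theta)=z^0+\int_0^kG(-\sigma,\theta+\alpha\sigma)\,d\sigma.$$
If $v$ is transverse, this curve misses $\partial J$, and no intersection occurs at the omitted values of $\theta$. Otherwise there would be a connecting trajectory along which the index does not decrease.

The function $T$ tends to infinity at one end of $I$ and to a finite limit at the other. So for large $k$ the solutions of $T(s)=k$ have algebraic number $\pm1$, and
$$n_k=\pm\,c_k\cdot J.\tag{3.1}$$

**Lemma 3.2.** *For every $k_0$, the following set of parameters is open and dense in $\mathcal P$: those for which some $c_k$ with $k\ge k_0$ misses $\partial J$ and satisfies $|c_k\cdot J|>a_k$.*

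*Proof.* Openness is clear. For density, approximate $G$ by a trigonometric polynomial. Take a large prime $k$ exceeding its degree, and approximate $\alpha$ by $m/k$ with $k\nmid m$.

For each nonconstant harmonic $e^{2\pi i(jt+l\theta)}$ of $G$, the number $(l\alpha-j)k$ is a nonzero integer. So this harmonic contributes nothing to $c_k$, and $c_k\equiv z^0+kG_{00}$. Change $G_{00}$ by $O(1/k)$ so that this point of $T^2$ is an endpoint $e$ of $J$.

Now add $\varepsilon e^{2\pi iN(mt+k\theta)}$ to $G$. This function is constant along the flow of $Y$, so
$$c_k(\theta)=e+k\varepsilon e^{2\pi iNk\theta}.$$
For small $\varepsilon>0$ we get $|c_k\cdot J|=Nk$. Choose $N$ large, and then $\varepsilon$ small. $\square$

### C. Proof of Theorem B

By Baire's theorem, Lemmas 3.1 and 3.2, and (3.1), there are parameters for which $v$ is transverse and $|n_k|>a_k$ infinitely often. It remains to make the data analytic.

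*The vector field.* It is analytic outside the collars. Over each collar, take the coordinates obtained by flowing along $-v$ from its upper end. In these coordinates $v$ is constant. The change from the original coordinates is a composition of two analytic fibre flows, whose times are integrals of the functions $b$. Near either end of the collar these times are affine functions of the collar coordinate, so the change is analytic there.

We have thus obtained an analytic structure, compatible with the smooth one, in which $v$ is analytic. By the embedding theorem [12], smooth maps can be approximated by analytic ones, and this structure is isomorphic to the standard one.

*The function.* Replace $f$ by a $C^2$-close analytic map with the same 2-jets at the zeros. The inequality $df(v)>0$ persists off the zeros, since $df(v)$ is bounded below by a positive multiple of the squared distance to them.

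*The metric.* We need a positive definite analytic section $Q$ of $\operatorname{Sym}^2TM$ with $Q\,df=v$. Local solutions clearly exist away from the zeros.

Near a zero, the functions $p_i=\partial f/\partial x_i$ are analytic coordinates, and
$$v=Q_0p+\sum c_{ijk}(p)\,p_jp_k\,e_i,$$
with $Q_0$ symmetric and positive definite. Put $E_{ij}=e_i\otimes e_j+e_j\otimes e_i$. The identity
$$p_jp_k\,e_i=\tfrac12(p_kE_{ij}+p_jE_{ik}-p_iE_{jk})\,p$$
gives a positive definite local solution there too.

The kernel of $Q\mapsto Q\,df$ is a coherent analytic sheaf. By Cartan's Theorems A and B [9], it is generated by global sections and its first cohomology vanishes. So there is a global analytic solution $Q_*$, not necessarily positive. Gluing positive local solutions by a partition of unity gives a positive solution $Q_*+\sum u_jQ_j$, where the $Q_j$ are finitely many global analytic sections of the kernel and the $u_j$ are smooth. Approximate the $u_j$ by analytic functions. $\square$

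## §4. Three-manifolds

For Theorem C we need only treat $n=3$ and the indices $2,1$. In every other case one of the two discs is one-dimensional, and there are at most two trajectories. By Lemma 1.1 we may assume that $\omega=df$, where $f$ has distinct critical values.

### A. An intersection cocycle

Lift $f$ to $F:\widetilde M\to\mathbf R$, and lift a Riemannian metric from $M$. Choose a periodic increasing sequence of regular levels $V_j$ of $F$, with at most one critical value between consecutive levels. Any one of them may be labelled $V_0$. The constants $C$ below depend neither on $j$ nor on this labelling.

Among the critical points above $V_0$, let $X$ be the union of the ascending discs of those of index 2 or 3. Let $Y$ be the union of the ascending discs of those of index 1.

Trajectory segments between consecutive levels have uniformly bounded length, so these unions are locally finite. By transversality, the frontier of an ascending disc consists of ascending discs of higher index. Hence $X$ is closed, $X\cap V_j$ is discrete, and $Y$ is a cooriented surface closed in $\widetilde M\setminus X$.

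For a path $\gamma$ in $\widetilde M\setminus X$, let $\alpha(\gamma)$ be the vector of its intersection numbers with the discs which make up $Y$. An endpoint lying on $Y$ is regarded as lying on the positive side. We give these vectors the $\ell^1$-norm. The function $\alpha$ is additive. It is invariant under homotopies in $\widetilde M\setminus X$ during which the endpoints are fixed or move along trajectories.

Let $p$ be a critical point of index 2 above $V_0$, and let $r(p)$ be the norm of $\alpha$ on its descending circle. Thus $r(p)$ is the sum of the absolute values of the incidence numbers of $p$ with the points of index 1 above $V_0$. This is the quantity we must estimate.

If $z\in X\cap V_j$ lies on the ascending line of $p$, put $r(z)=r(p)$. A small loop around $z$ descends to a circle parallel to the descending circle of $p$. So $\alpha$ has norm $r(z)$ on this loop.

Fix $\varrho$ much smaller than the injectivity radii of the $V_j$. A *disc* will mean a geodesic disc of radius $\varrho$ in some $V_j$. A *short path* is a broken geodesic in $V_j\setminus X$ with at most two edges and length at most $2\delta$, where $\delta\ll\varrho$ is chosen below. Put
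$$R_j=\sup_{\text{discs }D\subset V_j}\ \sum_{z\in X\cap D}r(z),\qquad P_j=\sup_{\text{short }\gamma\subset V_j}\|\alpha(\gamma)\|.$$
Then $R_0=P_0=0$. For a piecewise smooth regular path, let $\kappa(\gamma)$ be the sum of its length, its number of pieces and its total absolute geodesic curvature.

**Lemma 4.1.** *Let $\gamma$ be such a path in $V_j\setminus X$.*

1. *If $\gamma$ is a loop contained in a disc, then $\|\alpha(\gamma)\|\le C\kappa(\gamma)R_j$.*
2. *In general, $\|\alpha(\gamma)\|\le C\kappa(\gamma)(P_j+R_j)$.*

*Proof.* 1. In normal coordinates, cut $\gamma$ into at most $C\kappa(\gamma)$ arcs, along each of which the tangent turns by less than $\pi/2$. Each arc is a graph over a line, so it misses some ray issuing from any given point not on it. Thus the winding number of $\gamma$ about any point off $\gamma$ is at most $C\kappa(\gamma)$ in absolute value. In the disc minus $X$, the loop is homologous to the sum of small loops around the points of $X$, weighted by these winding numbers.

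2. Cut $\gamma$ into at most $C\kappa(\gamma)$ arcs of length at most $\delta$. Close each arc by a short path, which exists because $X\cap V_j$ is discrete. Apply assertion 1. $\square$

### B. Proof of Theorem C

Put $E_j=1+P_j+R_j$. If $p$ has index 2 and lies between $V_j$ and $V_{j+1}$, its descending circle in $V_j$ has bounded $\kappa$. So Lemma 4.1 gives
$$r(p)\le CE_j.\tag{4.1}$$
We claim that $E_{j+1}\le CE_j$.

*Estimate of $R_{j+1}$.* Consider the points of $X$ in a disc of $V_{j+1}$. A bounded number of them descend to critical points between the two levels, and (4.1) applies to these. The others descend injectively to $X\cap V_j$, with the same values of $r$. Their images form a set of bounded diameter in $\widetilde M$, which is covered by a bounded number of discs. Hence $R_{j+1}\le CE_j$.

*Estimate of $P_{j+1}$.* Let $S^+\subset V_{j+1}$ and $S^-\subset V_j$ be the ascending and descending spheres of a critical point of index $i$ between the levels. If $i=3$, then $S^+$ is empty. If $i=0$, then $S^+$ is a component of $V_{j+1}$ disjoint from $Y$.

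For $i=1,2$, the standard form of $v$ provides tubular neighbourhoods of $S^\pm$ in which the descent is
$$(su,w)\longmapsto(u,sw),\qquad s>0,\quad u\in S^{i-1},\quad w\in S^{2-i}.$$
One of $u,w$ is an angle and the other is a sign. Radial segments, and circular arcs $s=\mathrm{const}$ making at most one turn, have uniformly bounded $\kappa$ in both levels. Choose these neighbourhoods thin and equivariantly, and then choose $\delta$ small.

Let $\gamma\subset V_{j+1}$ be a short path. Suppose first that it avoids the neighbourhoods of half the size. The descent has bounded derivatives along $\gamma$, and so does its inverse. The image of $\gamma$ has bounded $\kappa$, and Lemma 4.1 gives $\|\alpha(\gamma)\|\le CE_j$.

Otherwise both ends of $\gamma$ lie in one neighbourhood. Join them by a path $\gamma'$ made of five arcs, alternately radial and circular, which lies in a common disc with $\gamma$. Take the first and last arcs very short and the other three generic. Then $\gamma'$ misses $X$. It misses $S^+$ if $i=2$, and meets $S^+$ transversally in at most three points if $i=1$.

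Sufficiently small subarcs around these points contribute at most 3 to $\|\alpha(\gamma')\|$. The remaining pieces descend to paths of bounded $\kappa$ in $V_j$. Thus $\|\alpha(\gamma')\|\le CE_j$. Applying Lemma 4.1(1) to the loop formed by $\gamma$ and $\gamma'$, we get
$$\|\alpha(\gamma)\|\le CE_j+CR_{j+1}\le C'E_j.$$

This proves the claim, so $E_j\le C^j$. Given $\tilde x$ and $L$, choose $V_0$ just below the level $F(\tilde x)-L$. The number of levels between $V_0$ and $\tilde x$ is $O(L+1)$, and (4.1) gives the exponential estimate. $\square$

## §5. Exponential estimates on a $C^\infty$-dense set

### A. A Nash model of an elementary cobordism

A *Nash* submanifold of Euclidean space, or a *Nash* map, is one which is analytic and semialgebraic. A *Nash structure* on a closed manifold is a diffeomorphism onto a Nash submanifold. We use the following facts (see [5], and [17] for the last one).

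**(N1)** Every closed manifold has a Nash structure. A compact Nash submanifold has a semialgebraic neighbourhood with a Nash submersive retraction onto it.

**(N2)** An analytic map on a connected Nash manifold is Nash if it is Nash on some nonempty open subset.

**(N3)** A semialgebraic set is a projection of a real algebraic set. Its dimension equals the complex dimension of its complex Zariski closure.

**(N4)** An algebraic set in $\mathbf R^s$ defined by equations of degree at most $D$ has at most $D(2D-1)^{s-1}$ connected components.

Let $v$ be a gradient of a Morse map $f$. Let $W\subset M$ be a cobordism between two regular levels which contains exactly one critical point $p$. Denote its upper and lower boundaries by $\partial_1W$ and $\partial_0W$, and the ascending and descending spheres by $S^+$ and $S^-$. The descent is a diffeomorphism
$$T:\partial_1W\setminus S^+\to\partial_0W\setminus S^-.$$

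**Lemma 5.1.** *There are Nash structures on $\partial_1W$ and $\partial_0W$ in which $S^+$, $S^-$ and $T$ are semialgebraic.*

*Proof.* Product components and critical points of extreme index are handled by (N1). So assume that $W$ is connected, that $0<\operatorname{ind}p<n$, and that $f(p)=0$.

*An auxiliary vector field.* Let $\Phi$ be a standard chart on a closed ball $\overline U\subset\operatorname{Int}W$ around $p$. It carries $v$ to $\ell=(-x_-,x_+)$. Give $M$ a Nash structure and approximate a smooth extension of $\Phi$ by a polynomial map. On $\overline U$ the two maps differ by a diffeomorphism close to the identity. Transporting the structure by an extension of this diffeomorphism, we may assume that $\Phi$ is the restriction of a Nash map $\Phi:M\to\mathbf R^n$.

Using the induced Riemannian metric, put
$$X=d\Phi^*\operatorname{adj}(d\Phi\,d\Phi^*)(\ell\circ\Phi),\qquad J=\det(d\Phi\,d\Phi^*),$$
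where $\operatorname{adj}$ is the adjugate matrix. Then $X$ is a Nash vector field and $d\Phi(X)=J\cdot\ell\circ\Phi$. It vanishes where $J=0$, and on $U$ it is a positive multiple of $v$.

*Two hypersurfaces.* Let $\beta\ge0$ be supported in $U$ and equal to 1 near $p$. For small $\varepsilon>0$, the hypersurfaces
$$V_1=\{f=\varepsilon\beta\},\qquad V_0=\{f=-\varepsilon\beta\}$$
are transverse to $v$, and the flow identifies $V_i$ with $\partial_iW$. They coincide outside $\operatorname{supp}\beta$.

Put $g_0=f+\varepsilon\beta$. Since $Xg_0>0$ on $U\setminus p$, there is a smooth function $e_0$ supported in $\operatorname{supp}\beta$ such that $(Xg_0)^2e_0=2\varepsilon\beta$ near $V_1$. Approximate $g_0,e_0$ in $C^\infty(W)$ by polynomials $g,e$, and put $h=Xg$. Let $V_0'$ be the part of $\{g=0\}$ near $V_0$, and let $V_1'$ be the part of $\{g=h^2e\}$ near $V_1$.

These are compact Nash hypersurfaces, again identified with $\partial_iW$ by the flow. We regard $S^\pm$ and $T$ as defined on them. The spheres lie in $U$ and are cut out by coordinate subspaces, so they are semialgebraic.

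*An analytic substitute for $T$.* Choose open sets with $\operatorname{supp}\beta\subset U'\Subset U''\Subset U$. For the flow $X^s$ of $X$, write
$$g(X^sz)=g(z)+sh(z)+s^2R(z,s),$$
with $R$ analytic. Let $z\in V_1'\setminus U'$, so that $g(z)=h(z)^2e(z)$. As in Tougeron's implicit function theorem, substitute $s=h(z)\sigma$. The equation $g(X^sz)=0$ then follows from
$$e(z)+\sigma+\sigma^2R(z,h(z)\sigma)=0.$$
Outside $U'$ the function $e$ is $C^\infty$-small, while $R$ stays bounded with its derivatives as the approximation improves. So there is a small analytic solution $\sigma(z)$. The map $T'(z)=X^{h(z)\sigma(z)}z$ takes values in $V_0'$ and is $C^1$-close to the identity.

For $z\in V_1'\cap U''$, the trajectory segment from $z$ to $Tz$ stays in $U$. Indeed, along it $|f|\le\varepsilon\beta+o(1)$, whereas crossing $U\setminus U''$ changes $f$ by a definite amount. On $V'_1\cap U''\setminus U'$ both $T$ and $T'$ follow $v$-trajectories to $V_0'$, so they agree. Extend $T'$ by $T$ over $V_1'\cap U''\setminus S^+$.

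The map $T'$ is now analytic on $V_1'\setminus S^+$. The composition $T'T^{-1}$ is the identity near $S^-$ and is $C^1$-close to the identity elsewhere. So it extends to a diffeomorphism of $V_0'$.

*The map $T'$ is Nash.* The points $z$ and $T'z$ lie on one trajectory of $X$. Hence
$$\Phi(z)=\lambda(z)\star\Phi(T'z),\qquad\text{where }\lambda\star(x_-,x_+)=(\lambda^{-1}x_-,\lambda x_+),$$
and $\lambda(z)>0$ is continuous. The Nash map $V_0'\times\mathbf R_{>0}\to\mathbf R^n$ given by $(z',\lambda)\mapsto\lambda\star\Phi(z')$ is a local diffeomorphism wherever $h(z')\ne0$. So $T'$ is Nash near the preimages of such points.

These points are dense in $V_0'$. Indeed, $h$ is analytic and does not vanish on $S^-$, and $S^-$ meets every component of $V_0'$ because $W$ is connected. By (N2), $T'$ is Nash.

Finally, identify $\partial_1W$ with $V_1'$ by the flow, and $\partial_0W$ with $V_0'$ by the flow followed by $T'T^{-1}$. In these structures the descent is $T'$. $\square$

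### B. General position with a single matrix

Let $\mathbf F=\mathbf P(T^*\mathbf{CP}^N)$ be the variety of pairs consisting of a point and a hyperplane through it. It is projective of dimension $m=2N-1$, and $G=GL_{N+1}(\mathbf C)$ acts on it transitively.

**Lemma 5.2.** *Let $\mathcal A,\mathcal B\subset\mathbf F$ and $\mathcal C\subset\mathbf F\times\mathbf F$ be closed algebraic sets with $\dim\mathcal A+\dim\mathcal B<m$ and $\dim\mathcal C\le m$. Let $k\ge1$. Consider the set of $g\in G$ for which there exist $a_1,\dots,a_k\in\mathbf F$ with*
$$a_1\in\mathcal A,\qquad(ga_i,a_{i+1})\in\mathcal C\quad(i<k),\qquad ga_k\in\mathcal B.\tag{5.1}$$
*This set is a proper closed algebraic subset of $G$.*

*Proof.* It is closed because $\mathbf F$ is projective. We must find one $g$ outside it.

Put $\lambda(s)=\operatorname{diag}(1,s,\dots,s^N)$. Let $\Gamma\subset\mathbf F\times\mathbf F$ be the set of limits of pairs $(a_\nu,\lambda(s_\nu)a_\nu)$ with $s_\nu\to\infty$. It is the fibre over $\infty$ of the closure of an irreducible $(m+1)$-dimensional family of graphs. So it is algebraic, and $\dim\Gamma\le m$.

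Let $U,U'$ be the upper and lower unitriangular groups. For $u\in U$ and $u'\in U'$ we have $\lambda(s)u\lambda(s)^{-1}\to1$ and $\lambda(s)^{-1}u'\lambda(s)\to1$. Hence $\Gamma$ is invariant under $U\times U'$. By the Bruhat decomposition, each of these groups has finitely many orbits on $\mathbf F$. So $\Gamma$ is a finite union of products $O\times O'$ of orbits, with
$$\dim O+\dim O'\le m.\tag{5.2}$$

In a homogeneous variety, a general translate of one subvariety misses another if their dimensions add up to less than the ambient dimension [15]. Choose $(h,h')\in G\times G$ general in this sense for all the pairs
$$(hO,\mathcal A),\qquad(h'O',\mathcal B),\qquad(h'O'\times hO,\mathcal C),$$
where $O$ and $O'$ run over all orbits of $U$ and $U'$.

Suppose that (5.1) is solvable for $g=h'\lambda(s)h^{-1}$ with arbitrarily large $s$. Pass to a limit. The pairs $(a_i,ga_i)$ converge to points of sets $hO_i\times h'O_i'$ which satisfy (5.2). By the choice of $h$ and $h'$,
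$$\dim O_1\ge m-\dim\mathcal A,\qquad\dim O_i'+\dim O_{i+1}\ge m,\qquad\dim O_k'\ge m-\dim\mathcal B.$$
Adding these inequalities gives $\sum_i(\dim O_i+\dim O_i')>km$, which contradicts (5.2). $\square$

### C. Proof of Theorem E

Let $v\in\mathcal G(\omega)$. We may assume that $S(\omega)\ne\emptyset$. Choose $f$ by Lemma 1.1, and enclose its critical levels in disjoint cobordisms, each with one critical point.

Let $V^+$ and $V^-$ be the unions of their upper and lower boundaries, with the Nash structures of Lemma 5.1. We now write $S^\pm$ for the unions of the spheres, and $T:V^+\setminus S^+\to V^-\setminus S^-$ for the descent. The rest of $M$ is a product, and descent through it is a diffeomorphism $\sigma:V^-\to V^+$.

Let $V^+\subset\mathbf R^N$, and let $\pi$ be the retraction from (N1). Approximate $\sigma$ by a polynomial embedding $j:V^-\to\mathbf R^N$. For $g\in GL_{N+1}(\mathbf R)$ near the identity, acting by projective transformations, put
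$$\sigma_g=\pi\circ g\circ j.$$
This is a Nash diffeomorphism $C^\infty$-close to $\sigma$. By Lemma 1.2 it is the passage map of an $\omega$-gradient $v_g$ which is $C^\infty$-close to $v$ and equals $v$ on the cobordisms.

The connecting trajectories of $v_g$ which cross the product part $k$ times correspond to the sequences in $V^-$ satisfying
$$z_1\in S^-,\qquad z_{i+1}=T\sigma_gz_i\quad(i<k),\qquad\sigma_gz_k\in S^+.\tag{5.3}$$

*Transversality.* Let $\mathcal A$ and $\mathcal B$ be the projectivized conormal bundles of $j(S^-)$ and $\pi^{-1}(S^+)$ in $\mathbf R^N$. Put $\Psi=jT\pi$, and let $\mathcal C$ be the set of pairs
$$\big((u,[\Psi^*\eta]),\ (\Psi(u),[\eta])\big),\qquad\Psi^*\eta\ne0.$$
These sets are semialgebraic, of dimensions at most $N-1$, $N-1$ and $2N-1$. By (N3) their complex Zariski closures satisfy the hypotheses of Lemma 5.2.

Suppose that transversality fails along a trajectory (5.3). Then there are nonzero covectors $\theta_i$ of $V^+$ at the points $\sigma_gz_i$ such that

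- $\theta_k$ is conormal to $S^+$;
- $\theta_i=(\sigma_gT)^*\theta_{i+1}$;
- $\sigma_g^*\theta_1$ is conormal to $S^-$.

Put $a_i=(jz_i,[g^*\pi^*\theta_i])$, so that $ga_i=(gjz_i,[\pi^*\theta_i])$. These points satisfy (5.1).

By Lemma 5.2 this happens only for $g$ in a countable union of proper algebraic subsets, whose real points have measure zero. Fix $g$ near the identity and outside this union. Then $v_g$ is transverse.

*Counting.* For two zeros of adjacent indices, restrict (5.3) to their spheres. The solution set is finite. It is defined by $k+1$ semialgebraic conditions, each involving at most two of the $z_i$ and taken from a list independent of $k$.

Apply (N3) to each condition, with its own auxiliary variables. The solution set becomes a projection of an algebraic set in $\mathbf R^{ck}$ defined by equations of degree at most $D$, where $c$ and $D$ do not depend on $k$. By (N4) it has at most $(2D)^{ck}$ points.

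By Lemma 1.1, a trajectory of energy at most $L$ has $k=O(L+1)$. Summing over $k$ and over the pairs of zeros gives $N(L;v_g)\le Ce^{CL}$. $\square$
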